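\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
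\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\title{Closed Kleinian manifolds modelled on\\ reductive homogeneous spaces are complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a discrete subgroup of $G$ acts properly and cocompactly on a non-empty open subset of a connected homogeneous space $G/H$ of reductive type, then this subset is the whole of $G/H$. This settles the Kleinian case of the reductive Markus conjecture, with no restriction on the real ranks of $G$ and $H$. In particular, closed Kleinian pseudo-Riemannian manifolds of constant non-zero curvature are geodesically complete in every signature. More generally, a closed manifold modelled on $G/H$ is complete unless almost every point of its developing image is recurrent under the holonomy group. The proof has two parts. An estimate for Killing fields on $G/K$ reduces completeness to the non-vanishing of one homology group. A non-zero class in this group is then produced by the invariant measure and a degree computation.
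\end{abstract}

\section{Introduction}

\subsection{The problem and the main result}

Let $G$ be a linear reductive Lie group, and let $H$ be a closed subgroup with finitely many connected components such that $G/H$ is connected. We mainly have in mind the spaces \emph{of reductive type}, where $H$ is a reductive subgroup. A basic example is the pseudo-Riemannian hyperbolic space $\Hyp^{p,q}=\OO(p,q+1)/(\OO(p,q)\times\OO(1))$.

When $H$ is non-compact, compact Clifford--Klein forms $\Gamma\backslash G/H$ of such spaces are scarce. Kobayashi~\cite[Conj.~4.3]{Kob01} conjectured that they exist only if some reductive subgroup of $G$ acts properly and cocompactly on $G/H$. Discrete groups have more freedom if cocompactness is dropped. For instance, Boche\'nski--Morita~\cite{BM25} used convex cocompact representations to make hyperbolic lattices act properly on spaces where no non-compact semisimple group does.

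In other geometries, convex cocompact groups do give compact manifolds, once a closed invariant set is removed from the model.

\begin{example}\label{ex:flag}
A Schottky or cocompact Fuchsian subgroup of $\SL(2,\C)$ acts properly and cocompactly on the complement of its limit set in the Riemann sphere. Anosov representations give many similar domains in other flag manifolds (Guichard--Wienhard~\cite{GW12}).
\end{example}

It is thus natural to ask:
\begin{center}
\emph{Can one obtain new compact quotients by passing to an open subset\\ of a homogeneous space of reductive type?}
\end{center}

This question is part of the completeness problem. A connected manifold $M$ locally modelled on $G/H$ has a developing map $\dev\colon\widetilde M\to G/H$, equivariant under a holonomy homomorphism $\pi_1(M)\to G$. The manifold is \emph{complete} if $\dev$ is a covering onto $G/H$. It is \emph{Kleinian} if $\dev$ is a covering onto its image and the holonomy group acts properly discontinuously on that image (cf.\ Kulkarni--Pinkall~\cite{KP86}). Markus conjectured that closed affine manifolds with parallel volume are complete. The counterpart in our setting is the following (see Kassel--Tholozan~\cite[\S 1.4]{KT24}).

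\begin{conjecture}[Reductive Markus conjecture]\label{conj:markus}
Every closed manifold locally modelled on a homogeneous space of reductive type is complete.
\end{conjecture}

We prove the Kleinian case of this conjecture for all models. In its simplest form, our result is as follows.

\begin{theorem}[cf.\ Theorem~\ref{thm:detailed}]\label{thm:main}
Assume that $G/H$ carries a non-zero $G$-invariant Radon measure, as is the case whenever it is of reductive type. If a discrete subgroup of $G$ acts properly and cocompactly on a non-empty open subset $\Omega\subset G/H$, then $\Omega=G/H$. In particular, every closed Kleinian manifold locally modelled on $G/H$ is complete.
\end{theorem}

Nothing is assumed about the shape of $\Omega$, the algebraic structure of the discrete group, or its Zariski closure. Since symmetric spaces are geodesically complete, we obtain:

\begin{corollary}\label{cor:curvature}
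A closed Kleinian manifold locally modelled on a reductive symmetric space is geodesically complete. This applies to closed Kleinian pseudo-Riemannian manifolds of constant non-zero curvature, in any signature.
\end{corollary}

\subsection{Comparison to previous results}

If $H$ is compact, Conjecture~\ref{conj:markus} follows from the Hopf--Rinow theorem. Beyond this case, the classical result is the following.

\begin{fact}[Carri\`ere~\cite{Car89}, Klingler~\cite{Kli96}]
Every closed Lorentzian manifold of constant curvature is geodesically complete.
\end{fact}

No Kleinian hypothesis is needed here. The result has recently been extended to locally symmetric Lorentzian manifolds; see the account in Allout--Chaib~\cite{AC26}. The proofs of Carri\`ere and Klingler use that a divergent sequence in the Lorentz group contracts only one direction. For Kleinian manifolds, Tholozan was able to go further.

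\begin{fact}[Tholozan~\cite{Tho15}]
Closed Kleinian manifolds are complete if the model is one of the following:
\begin{itemize}
\item a simple Lie group $L$ of real rank $1$, with the action of $L\times L$;
\item $\C^{n+1}$ with the action of $\UU(n,1)\ltimes\C^{n+1}$, or $\C^3$ with the action of $\SO(3,\C)\ltimes\C^3$.
\end{itemize}
\end{fact}

In all these models the isotropy group has real rank $1$. Recent work has reached signature $(2,2)$, for models with a non-reductive isometry group. Diaf--Galiay--Hanounah~\cite{DGH26a} proved the completeness of closed Kleinian flat manifolds of this signature, and Hanounah~\cite{Han25} treated some solvable symmetric spaces. To our knowledge, the literature does not contain Theorem~\ref{thm:main} even for $\Hyp^{2,2}$, or for the group manifold $\SL(3,\R)$.

Let us also compare our result with the known obstructions to the existence of compact quotients. Some of them, such as those of Benoist--Labourie~\cite{BL92} and Morita~\cite{Mor17}, apply to all closed manifolds locally modelled on $G/H$. Many others need a proper action on the whole space. This is the case for Benoist's obstruction~\cite{Ben96}, and for the following results.

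\begin{fact}[Calabi--Markus~\cite{CM62} and Kobayashi~\cite{Kob89} for (1); Kassel--Morita--Tholozan~\cite{KMT26} for (2)--(4)]\label{fact:nonexistence}
The following spaces have no compact Clifford--Klein form:
\begin{enumerate}[label={\upshape(\arabic*)}]
\item non-compact spaces $G/H$ of reductive type with $\rank_\R G=\rank_\R H$;
\item $\Hyp^{p,q}$, where $p,q\geqslant1$ and $p$ is not divisible by $2^{\lfloor q/2\rfloor}$;
\item $\SL(n,\R)/\SL(m,\R)$, where $n>m\geqslant2$;
\item $\OO(n+1,\C)/\OO(n,\C)$, where $n\geqslant 2$ and $n\neq3,7$.
\end{enumerate}
\end{fact}

Theorem~\ref{thm:main} extends every result of this kind to open subsets.

\begin{corollary}
A homogeneous space of reductive type models a closed Kleinian manifold only if it has a compact Clifford--Klein form. In particular, if $G/H$ is as in Fact~\ref{fact:nonexistence}, then no discrete subgroup of $G$ acts properly and cocompactly on a non-empty open subset of $G/H$.
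\end{corollary}

\subsection{A detailed version of the main result}\label{subsect:detailed}

From now on, $G$ and $H$ are assumed to be connected. We return to the general case only in the proof of Theorem~\ref{thm:main}. Let $K$ be a maximal compact subgroup of $G$ such that $K_H=K\cap H$ is a maximal compact subgroup of $H$. We put
\[
Y=G/H,\qquad o=eH\in Y,\qquad Y_0=K\cdot o\cong K/K_H,\qquad d=\dim Y_0.
\]

\begin{definition}
A \emph{cocompact development} $(N,\Gamma,\rho,\dev)$ consists of
\begin{itemize}
\item a non-empty connected manifold $N$;
\item a discrete group $\Gamma$ acting smoothly, freely, properly and cocompactly on $N$;
\item a homomorphism $\rho\colon\Gamma\to G$ and a $\rho$-equivariant local diffeomorphism $\dev\colon N\to Y$.
\end{itemize}
We let $\Gamma$ act on $Y$ through $\rho$. A point $v\in Y$ is \emph{non-recurrent} if it has a neighbourhood $U$ for which $\{\gamma\in\Gamma\mid\gamma v\in U\}$ is finite. Otherwise it is \emph{recurrent}.
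\end{definition}

A closed manifold locally modelled on $Y$ gives a cocompact development, with $N$ its universal cover. One may also take for $N$ its \emph{holonomy cover}, that is, the quotient of the universal cover by the kernel of the holonomy. Then $\Gamma$ is the holonomy group.

Consider the following conditions on a cocompact development. Null sets always refer to the Lebesgue measure class.
\begin{itemize}
\item (D-cov) \ --- \ $\dev$ is a finite covering onto $Y$.
\item (D-dom) \ --- \ $\Gamma$ acts properly on some non-empty invariant open subset of $\dev(N)$.
\item (D-fib) \ --- \ The points $v\in\dev(N)$ with $\dev^{-1}(v)$ finite do not form a null set.
\item (D-nr) \ --- \ The non-recurrent points of $\dev(N)$ do not form a null set.
\item (D-hom) \ --- \ $H_d(N;\Z)\neq0$.
\end{itemize}

\begin{theorem}\label{thm:detailed}
Assume that $Y$ carries a non-zero $G$-invariant Radon measure. Then the five conditions above are equivalent for every cocompact development. When they hold, $\Gamma$ acts properly and cocompactly on $Y$.
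\end{theorem}

The implications
\[
\text{(D-cov)}\Rightarrow\text{(D-dom)}\Rightarrow\text{(D-nr)},\qquad
\text{(D-cov)}\Rightarrow\text{(D-fib)}\Rightarrow\text{(D-nr)}
\]
are elementary. The substance of the theorem is $\text{(D-nr)}\Rightarrow\text{(D-hom)}\Rightarrow\text{(D-cov)}$. Applied to the holonomy cover, it gives information on all closed manifolds, Kleinian or not.

\begin{corollary}\label{cor:incomplete}
Let $Y$ be as in Theorem~\ref{thm:detailed}, and let $M$ be a closed connected manifold locally modelled on $Y$.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item If the holonomy group acts properly discontinuously on an invariant open subset of $Y$ which meets the developing image, for instance on a dense one, then $M$ is complete.
\item If $M$ is incomplete, then almost every point of the developing image is recurrent under the holonomy group, and has infinitely many preimages in the holonomy cover.
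\end{enumerate}
\end{corollary}

The implication $\text{(D-hom)}\Rightarrow\text{(D-cov)}$ comes from the next result, which needs no invariant measure.

\begin{theorem}\label{thm:homotopy}
Let $(N,\Gamma,\rho,\dev)$ be a cocompact development, and put $N_0=\dev^{-1}(Y_0)$.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item The inclusion of the $d$-dimensional submanifold $N_0$ into $N$ is a homotopy equivalence.
\item If $N_0$ is compact, then $\dev$ is a finite covering onto $Y$.
\end{enumerate}
\end{theorem}

\begin{remark}
Example~\ref{ex:flag} shows that the invariant measure cannot be omitted from Theorem~\ref{thm:main}. Nor can `discrete subgroup' be replaced by `closed subgroup'. Indeed, let $\SL(2,\R)\times\SL(2,\R)$ act on $Y=\SL(2,\R)$ by left and right multiplication. Let $U$ be the lower triangular unipotent group, and $B$ the identity component of the upper triangular group. Then the non-unimodular group $U\times B$ acts simply transitively on the open set of matrices with positive top left entry.
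\end{remark}

Let us describe the proofs. Neither of them looks at the boundary of the developing image or at divergent sequences in $H$, and this is why the real rank plays no role.

Each point $x=gK$ of the Riemannian symmetric space $X=G/K$ determines a compact submanifold $Y_x=gY_0$ of $Y$. To prove Theorem~\ref{thm:homotopy}, we show that the preimages $\dev^{-1}(Y_x)$ form a fibre bundle over $X$. The point is that, when $x$ moves at unit speed, they can be carried along at speed at most $1$ for a complete Riemannian metric on $N$.

To prove $\text{(D-nr)}\Rightarrow\text{(D-hom)}$, we choose an equivariant map $f\colon N\to X$ with $\dev(w)\in Y_{f(w)}$ for all $w$. We then fix a point $v\in Y$, rather than a point of $X$, and consider
\[
\{w\in N\mid v\in Y_{f(w)}\}.
\]
For generic $v$, this is a $d$-dimensional manifold. The invariance of the measure makes it compact for almost every non-recurrent $v$. Its image in $H_d(Y;\Z)\cong\Z$ turns out to be, up to sign, the number of preimages of $v$.

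\begin{remark}
Several ingredients have antecedents. The family $(Y_x)_{x\in X}$ is central to Tholozan's work on volumes of compact Clifford--Klein forms~\cite{Tho15b}. Our lifting argument is that of Ehresmann's fibration theorem, and the bound on the speed is close in spirit to Kassel--Tholozan's proof of sharpness~\cite{KT24}. Kassel--Morita--Tholozan~\cite{KMT26} also derive topological information about $Y_0\subset Y$ from the compactness of an incidence set. In these works the action on $Y$ is assumed to be proper, whereas here properness is the conclusion. The measure-theoretic input, Lemma~\ref{lem:recurrence}, is a classical observation from the theory of the Hopf decomposition.
\end{remark}

\subsection{Outline of the paper}

Section~\ref{sect:prelim} fixes notation and collects the standard material we need. Theorem~\ref{thm:homotopy} is proved in Section~\ref{sect:homotopy}. In Section~\ref{sect:cycle}, we construct the compact cycle and deduce Theorems~\ref{thm:detailed} and~\ref{thm:main}. The construction of the cycle does not depend on Section~\ref{sect:homotopy}. Section~\ref{sect:questions} discusses the two cases that our method does not settle, namely non-Kleinian manifolds and flat models.

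\section{Preliminaries}\label{sect:prelim}

\subsection{Linear reductive Lie groups}

We realize $G$ as a closed subgroup of some $\GL(r,\R)$ which is stable under transposition, with $K=G\cap\OO(r)$. Let $\g=\kk\oplus\p$ be the decomposition of its Lie algebra into skew-symmetric and symmetric matrices. The inner product $\operatorname{tr}(\xi\,{}^t\xi')$ on $\g$ is $\Ad(K)$-invariant. For $A\in\p$, the operator $\ad A$ is symmetric and exchanges $\kk$ and $\p$.

We give $X=G/K$ the $G$-invariant Riemannian metric defined by this inner product on $\p$, and write $x_0=eK$. The map $A\mapsto\exp(A)x_0$ is a diffeomorphism from $\p$ to $X$.

\begin{fact}[{Cartan--Iwasawa--Malcev; see \cite[Ch.~XV, Thm.~3.1]{Hoc65}}]\label{fact:CIM}
A maximal compact subgroup $K_L$ of a connected Lie group $L$ is connected, and $L/K_L$ is diffeomorphic to a Euclidean space.
\end{fact}

We use three consequences.
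\begin{itemize}
\item The principal bundle $H\to H/K_H$ has a smooth section $s\colon H/K_H\to H$.
\item The manifold $Y$ has a $G$-invariant orientation, and $Y_0$ has a $K$-invariant orientation, because $H$ and $K_H$ are connected.
\item The inclusion $Y_0\hookrightarrow Y$ is a homotopy equivalence, because $K\hookrightarrow G$ and $K_H\hookrightarrow H$ are. Thus $H_d(Y;\Z)\cong\Z$ is generated by $[Y_0]$.
\end{itemize}

For $\xi\in\g$ and a point $x$ of a $G$-manifold, we write $\xi\cdot x=\frac{d}{dt}\big|_{t=0}\exp(t\xi)x$. For $y=gK\in X$, we put
\[
\p_y=\Ad(g)\p,\qquad\|\xi\|_y=\|\Ad(g^{-1})\xi\|.
\]
The next lemma is the usual growth estimate for Jacobi fields in non-positive curvature.

\begin{lemma}\label{lem:killing}
For all $x,y\in X$, the linear map $\p_y\to T_xX$, $\xi\mapsto\xi\cdot x$, is bijective and satisfies
\[
\|\xi\cdot x\|\geqslant\|\xi\|_y.
\]
Its inverse depends smoothly on $(x,y)$.
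\end{lemma}

\begin{proof}
By equivariance, we may assume that $y=x_0$ and $x=\exp(A)x_0$ with $A\in\p$. The isometry $\exp(-A)$ sends $\xi\cdot x$ to the $\p$-component of $e^{-\ad A}\xi$, which is $\cosh(\ad A)\xi$. The operator $\cosh(\ad A)$ preserves $\p$, is symmetric, and has all its eigenvalues $\geqslant1$. This gives the inequality and the bijectivity. These maps form a smooth isomorphism of vector bundles over $X\times X$, whose inverse is therefore smooth.
\end{proof}

\subsection{Frame bundles}\label{subsect:frames}

Let $(N,\Gamma,\rho,\dev)$ be a cocompact development. We write $F_*$ for the differential of a smooth map $F$, and also for the map induced in homology. Put
\[
P=\{(w,g)\in N\times G\mid\dev(w)=g\cdot o\},
\]
and let $\pi\colon P\to N$ and $D\colon P\to G$ be the two projections. Then $P$ is a closed submanifold of $N\times G$, the map $\pi$ is a principal $H$-bundle, and $D$ is a local diffeomorphism. The commuting actions of $\Gamma$ and $H$ are given by $\gamma(w,g)h=(\gamma w,\rho(\gamma)gh)$.

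The bundle $\Gamma\backslash P/K_H\to\Gamma\backslash N$ has contractible fibres by Fact~\ref{fact:CIM}, so it has a smooth section. In other words, there is a smooth $\Gamma$-invariant principal $K_H$-subbundle
\[
Q\subset P.
\]
We fix such a $Q$. For $w\in N$, choose $g$ with $(w,g)\in Q$, and set
\[
f(w)=gK\in X,\qquad\|t\|=\big\|g_*^{-1}\dev_*(t)\big\|_{\g/\h}\quad(t\in T_wN).
\]
Here $T_oY=\g/\h$ has the quotient norm. Neither expression depends on the choice of $g$. We thus obtain a smooth equivariant map $f\colon N\to X$ and a $\Gamma$-invariant Riemannian metric on $N$. This metric is complete, since $\Gamma\backslash N$ is compact.

For $\xi\in\g$, the vector $g_*^{-1}(\xi\cdot\dev(w))$ is the class of $\Ad(g^{-1})\xi$ in $\g/\h$. Hence
\begin{equation}\label{eq:speed}
t\in T_wN,\quad\dev_*(t)=\xi\cdot\dev(w)\qquad\Longrightarrow\qquad\|t\|\leqslant\|\xi\|_{f(w)}.
\end{equation}

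\subsection{Non-recurrent points}

A non-recurrent orbit may still accumulate somewhere. In the presence of an invariant measure, this almost never happens.

\begin{lemma}\label{lem:recurrence}
Let a countable group $\Gamma$ act on a manifold $Y$ by homeomorphisms preserving a Radon measure $\vol$. Let $B\subset Y$ be compact. Then, for $\vol$-almost every non-recurrent point $v$, the set $\{\gamma\in\Gamma\mid v\in\gamma B\}$ is finite.
\end{lemma}

\begin{proof}
For a member $U$ of a countable base of open sets and an integer $c\geqslant1$, consider the Borel set
\[
A=\big\{v\in U\ \big|\ \#\{\gamma\mid\gamma v\in U\}\leqslant c\big\}.
\]
The set of non-recurrent points is the union of these countably many sets. It therefore suffices to treat one of them.

Every $y\in Y$ satisfies $\#\{\gamma\mid\gamma y\in A\}\leqslant c$. Indeed, this number is constant along the orbit of $y$, it vanishes if the orbit misses $A$, and it is at most $c$ if $y\in A$. By the invariance of the measure,
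\begin{align*}
\int_A\#\{\gamma\mid v\in\gamma B\}\,d\vol(v)
&=\sum_{\gamma\in\Gamma}\vol(A\cap\gamma B)=\sum_{\gamma\in\Gamma}\vol(\gamma^{-1}A\cap B)\\
&=\int_B\#\{\gamma\mid\gamma y\in A\}\,d\vol(y)\leqslant c\vol(B)<\infty.
\end{align*}
So the first integrand is finite almost everywhere on $A$.
\end{proof}

\section{Proof of Theorem~\ref{thm:homotopy}}\label{sect:homotopy}

We keep the notation of Subsection~\ref{subsect:frames}, and consider the submersion
\[
\beta\colon P\to X,\qquad(w,g)\mapsto gK.
\]

\begin{lemma}\label{lem:lift}
Every complete smooth vector field $T$ on $X$ has a lift $\widehat T$ through $\beta$ which is smooth, $K_H$-invariant and complete.
\end{lemma}

\begin{proof}
Let $u=(w,g)\in P$ and $x=\beta(u)$. By Lemma~\ref{lem:killing}, there is a unique element
\[
\xi(u)\in\p_{f(w)}\qquad\text{with}\qquad\xi(u)\cdot x=T(x).
\]
It depends smoothly on $u$, and $\|\xi(u)\|_{f(w)}\leqslant\|T(x)\|$. As $D$ is a local diffeomorphism, we can define a smooth vector field $\widehat T$ on $P$ by
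\[
D_*\widehat T(u)=\frac{d}{dt}\Big|_{t=0}\exp(t\xi(u))\,g.
\]
Projecting this equality from $G$ to $X$ and to $Y$ gives
\[
\beta_*\widehat T(u)=T(x),\qquad\dev_*\big(\pi_*\widehat T(u)\big)=\xi(u)\cdot\dev(w).
\]
The first equality says that $\widehat T$ lifts $T$. The second, together with \eqref{eq:speed}, yields
\begin{equation}\label{eq:lift}
\|\pi_*\widehat T(u)\|\leqslant\|T(\beta(u))\|.
\end{equation}
Since $\xi(um)=\xi(u)$ for $m\in K_H$, the field $\widehat T$ is $K_H$-invariant.

Let $c$ be an integral curve of $\widehat T$ defined on a bounded interval. Then $\beta\circ c$ is an integral curve of the complete field $T$, so it stays in a compact subset of $X$. By \eqref{eq:lift}, the curve $\pi\circ c$ has finite length. It therefore stays in a compact subset of the complete Riemannian manifold $N$.

The map $(\pi,\beta)\colon P\to N\times X$ is proper, because $P$ is closed in $N\times G$ and $K$ is compact. Hence $c$ stays in a compact subset of $P$. This proves that $\widehat T$ is complete.
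\end{proof}

\begin{proposition}\label{prop:product}
Let $F=\beta^{-1}(x_0)$. There is a $K_H$-equivariant diffeomorphism $F\times X\to P$ which restricts to the inclusion on $F\times\{x_0\}$, and which turns $\beta$ into the second projection.
\end{proposition}

\begin{proof}
Identify $(X,x_0)$ with $(\R^\ell,0)$ by a diffeomorphism. The coordinate vector fields are complete. Let $\Phi^1_t,\dots,\Phi^\ell_t$ be the flows of their lifts given by Lemma~\ref{lem:lift}. The map
\[
F\times\R^\ell\to P,\qquad(u,t_1,\dots,t_\ell)\mapsto\Phi^\ell_{t_\ell}\circ\dots\circ\Phi^1_{t_1}(u)
\]
has the required properties. Its inverse sends $u\in P$ to $\big(\Phi^1_{-t_1}\circ\dots\circ\Phi^\ell_{-t_\ell}(u),\,t_1,\dots,t_\ell\big)$, where $(t_1,\dots,t_\ell)=\beta(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
We have $F=\{(w,k)\in N\times K\mid\dev(w)=k\cdot o\}$. Thus $\pi$ restricts to a principal $K_H$-bundle $F\to N_0$.

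(1) The inclusion of $N_0$ into $N$ is the composite
\[
N_0=F/K_H\hookrightarrow P/K_H\to N.
\]
The first arrow is a homotopy equivalence by Proposition~\ref{prop:product}. So is the second, being a fibre bundle with contractible fibre $H/K_H$.

(2) If $N_0$ is compact, then so is $F$, and $\beta$ is proper by Proposition~\ref{prop:product}. As $\beta$ factors through $D$, the map $D$ is proper too. Any compact set $B\subset Y$ is the image of a compact set $B'\subset G$, and $\dev^{-1}(B)=\pi(D^{-1}(B'))$. Hence $\dev$ is proper. A proper local diffeomorphism from a non-empty manifold to a connected one is a surjective finite covering.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:detailed}}\label{sect:cycle}

The main step is the following proposition.

\begin{proposition}\label{prop:cycle}
Assume that $Y$ carries a non-zero $G$-invariant Radon measure, and let $(N,\Gamma,\rho,\dev)$ be a cocompact development. For almost every non-recurrent point $v\in Y$, the set $\dev^{-1}(v)$ is finite, and there is a class $\zeta\in H_d(N;\Z)$ with
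\[
\dev_*\zeta=(-1)^d\cdot\#\dev^{-1}(v)\cdot[Y_0]\quad\text{in }H_d(Y;\Z).
\]
\end{proposition}

\begin{proof}
We proceed in four steps.

\medskip
\textbf{Step 1: the incidence manifold.} Let $W$ be the quotient of $Q\times Y_0$ by the relation $(u,y)\sim(um,m^{-1}y)$ for $m\in K_H$. Define smooth maps
\begin{align*}
a&\colon W\to N,&a[u,y]&=\pi(u),\\
b&\colon W\to Y,&b[u,y]&=D(u)\cdot y,\\
\sigma&\colon N\to W,&\sigma(\pi(u))&=[u,o].
\end{align*}
The group $\Gamma$ acts on $W$ through its action on $Q$, and all three maps are equivariant. The map $a$ is a fibre bundle with compact fibre $Y_0$. Therefore $\Gamma\backslash W$ is compact, and $\dim W=\dim Y+d$. Moreover,
\begin{equation}\label{eq:section}
a\circ\sigma=\mathrm{id}_N,\qquad b\circ\sigma=\dev.
\end{equation}

Fix invariant orientations of $Y$ and $Y_0$. Orient $N$ so that $\dev$ preserves orientation. Orient the fibre of $a$ over $\pi(u)$ by the identification $y\mapsto[u,y]$ with $Y_0$; the result does not depend on $u$. Finally, orient $W$ by taking the base directions first and the fibre directions second.

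\medskip
\textbf{Step 2: compact fibres.} Choose a compact set $C\subset W$ with $\Gamma C=W$, and put $B=b(C)$. If $b^{-1}(v)$ meets $\gamma C$, then $v\in\gamma B$. The invariant measure of $Y$ is given by a smooth positive density. By Lemma~\ref{lem:recurrence} and Sard's theorem, almost every non-recurrent point $v$ thus has the following two properties:
\begin{itemize}
\item the closed set $b^{-1}(v)$ meets only finitely many translates $\gamma C$, and so is compact;
\item $v$ is a regular value of $b$.
\end{itemize}

Fix such a point $v=g_0\cdot o$. Replacing $\dev$, $D$ and $b$ by their composites with $g_0^{-1}$, and conjugating $\rho$ accordingly, we may assume that $v=o$. Then
\[
Z=b^{-1}(o)
\]
is a compact $d$-dimensional manifold without boundary, possibly disconnected or empty. We orient it as follows: if $E$ is a complement of $T_zZ$ in $T_zW$, oriented by the isomorphism $b_*\colon E\to T_oY$, then $T_zW=E\oplus T_zZ$ as oriented spaces. We put
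\[
\zeta=a_*[Z]\in H_d(N;\Z).
\]

\medskip
\textbf{Step 3: a map from $Z$ to $Y_0$.} Write a point of $W$ as $z=[u,k\cdot o]$ with $k\in K$. The formula $\eta(z)=D(u)kK_H$ gives a well-defined smooth map $W\to G/K_H$. We have $z\in Z$ if and only if $D(u)k\in H$. So $\eta$ restricts to a smooth map $Z\to H/K_H$. Using the section $s\colon H/K_H\to H$, define
\begin{equation}\label{eq:phi}
\varphi(z)=s(\eta(z))^{-1}\cdot\dev(a(z))\qquad(z\in Z).
\end{equation}
Here $s(\eta(z))=D(u)km$ for some $m\in K_H$, and $\dev(a(z))=D(u)\cdot o$. Therefore
\[
\varphi(z)=m^{-1}k^{-1}\cdot o.
\]
This shows that $\varphi$ is a smooth map from $Z$ to $Y_0$. It also shows that $\varphi(z)=o$ if and only if $k\in K_H$, that is, if and only if $z\in\sigma(N)$. By \eqref{eq:section},
\begin{equation}\label{eq:preimage}
\varphi^{-1}(o)=\sigma\big(\dev^{-1}(o)\big).
\end{equation}

As $H/K_H$ is contractible and $H$ is connected, the map $s\circ\eta\colon Z\to H$ is homotopic to the constant map $e$. Hence $\varphi$ and $\dev\circ\,a|_Z$ are homotopic as maps to $Y$, and
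\begin{equation}\label{eq:degree}
\dev_*\zeta=\deg(\varphi)\cdot[Y_0].
\end{equation}

\medskip
\textbf{Step 4: the degree.} We show that every $z\in\varphi^{-1}(o)$ is a regular point of $\varphi$, with sign $(-1)^d$. Write $z=\sigma(w)$ with $\dev(w)=o$, and put $h=s(\eta(z))\in H$. The image under $D$ of the fibre of $Q$ over $w$ is the coset $\eta(z)=hK_H$. Thus $u=(w,h)$ belongs to $Q$.

Let $j\colon Y_0\to W$ be the map $y\mapsto[u,y]$. By our conventions,
\[
T_zW=\sigma_*(T_wN)\oplus j_*(T_oY_0)
\]
as oriented spaces. By \eqref{eq:section}, $b_*$ maps the first summand isomorphically onto $T_oY$, preserving orientation. On the second summand, we have $b_*j_*t=h_*t$. It follows that
\[
\lambda\colon T_oY_0\to T_zZ=\ker b_*,\qquad\lambda(t)=j_*t-\sigma_*\dev_*^{-1}(h_*t)
\]
is an isomorphism, where $\dev_*$ is the differential at $w$. It preserves orientation, since $\lambda(t)\equiv j_*t$ modulo the first summand.

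As $a\circ j$ is constant and $a\circ\sigma=\mathrm{id}_N$, we get
\[
(\dev\circ\,a)_*\lambda(t)=-h_*t.
\]
Now differentiate \eqref{eq:phi} at $z$. The variation of $s\circ\eta$ contributes nothing, because this map takes its values in $H$, which fixes the point $\dev(a(z))=o$. Therefore
\[
\varphi_*\lambda(t)=h_*^{-1}(\dev\circ\,a)_*\lambda(t)=-t.
\]
This proves the claim.

So $o$ is a regular value of $\varphi$. Since $Z$ is compact, the set \eqref{eq:preimage} is finite, and
\[
\deg(\varphi)=(-1)^d\cdot\#\dev^{-1}(o).
\]
Together with \eqref{eq:degree}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detailed}]
Assume (D-cov). Then $\dev$ is proper and surjective. If $B\subset Y$ is compact and $\gamma B$ meets $B$, then $\gamma\dev^{-1}(B)$ meets the compact set $\dev^{-1}(B)$. So $\Gamma$ acts properly on $Y$. It acts cocompactly because $\dev$ is surjective. This proves the last assertion of the theorem, and it gives (D-dom). The condition (D-fib) clearly holds as well.

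If $\Gamma$ acts properly on an invariant open set, then every point of this set is non-recurrent. Thus (D-dom) implies (D-nr).

Suppose next that $v=\dev(w)$ has a finite fibre $S$. Let $C$ be a compact neighbourhood of $w$, so that $\dev(C)$ is a neighbourhood of $v$. If $\gamma v\in\dev(C)$, then $\gamma S$ meets $C$, and this happens for only finitely many $\gamma$. So $v$ is non-recurrent. Thus (D-fib) implies (D-nr).

Assume (D-nr). Then the conclusion of Proposition~\ref{prop:cycle} holds for some $v\in\dev(N)$. For this $v$, the class $\dev_*\zeta$ is a non-zero multiple of the generator of $H_d(Y;\Z)\cong\Z$. Hence $\zeta\neq0$, and (D-hom) holds.

Finally, assume (D-hom). By Theorem~\ref{thm:homotopy}~(1), $N_0$ is a connected $d$-dimensional manifold without boundary, and $H_d(N_0;\Z)\neq0$. Such a manifold is compact. Theorem~\ref{thm:homotopy}~(2) now gives (D-cov).
\end{proof}

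\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $G$ and $H$ may have finitely many components. Let $G^0$ and $H^0$ be their identity components. Since $G/H$ is connected, $Y=G^0/H^0\to G/H$ is a finite covering, and $Y$ has a non-zero $G^0$-invariant Radon measure.

Intersect the given discrete group with $G^0$. The resulting finite-index subgroup acts properly and cocompactly on the preimage of $\Omega$ in $Y$. Let $N$ be a connected component of this preimage, and let $\Gamma_1$ be its stabilizer. Then $\Gamma_1\backslash N$ is a connected component of a compact space, so it is compact.

In particular, the linear group $\Gamma_1$ is finitely generated. By Selberg's lemma~\cite[Lem.~8]{Sel60}, it has a torsion-free subgroup $\Gamma$ of finite index, and $\Gamma$ acts freely on $N$.

The inclusions $N\hookrightarrow Y$ and $\Gamma\hookrightarrow G^0$ form a cocompact development satisfying (D-dom). By Theorem~\ref{thm:detailed}, $N=Y$. Hence $\Omega=G/H$.

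For a closed Kleinian manifold, we apply this to the action of the holonomy group on the developing image. The developing map is then a covering onto $G/H$.
\end{proof}

\section{Some open questions}\label{sect:questions}

\subsection{On non-Kleinian manifolds}

We have not proved Conjecture~\ref{conj:markus} in full. When $\pi_1(Y)$ is finite, completeness is the same as (D-cov). By Theorem~\ref{thm:detailed}, the conjecture for such $Y$ is then equivalent to a negative answer to the following question.

\begin{question}
Let $Y$ be of reductive type with finite fundamental group. Is there a closed manifold locally modelled on $Y$ such that almost every point of its developing image is recurrent under the holonomy group?
\end{question}

The hypothesis on $\pi_1(Y)$ is needed in this formulation. For example, a circle modelled on $Y=\SO(2)$ is complete, but its holonomy can be an irrational rotation.

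Theorem~\ref{thm:homotopy} restricts the topology of a counterexample. Suppose that $d=2$, and let $N$ be the universal cover of a closed incomplete manifold. Then $N_0$ is a simply connected non-compact surface, so $N$ is contractible. Thus a closed manifold locally modelled on $\Hyp^{p,2}$ is complete or aspherical.

\begin{question}
Can a closed aspherical manifold be locally modelled on $\Hyp^{p,2}$?
\end{question}

\subsection{On flat models}

The analogue of Theorem~\ref{thm:main} for the action of $\SL(n,\R)\ltimes\R^n$ on $\R^n$ is the Kleinian Markus conjecture, studied in \cite{DGH26a,DGH26b}. Our proof does not apply to it. The analogue of $Y_0$ is a point, so that (D-hom) is vacuous, and Lemma~\ref{lem:killing} is not available.

Lemma~\ref{lem:recurrence} still gives a partial result. It may be compared with the theorem of Goldman--Hirsch~\cite{GH86} that the holonomy of a closed affine manifold with parallel volume preserves no non-empty proper algebraic subset.

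\begin{proposition}
Let a discrete subgroup $\Gamma$ of $\SL(n,\R)\ltimes\R^n$ act freely, properly and cocompactly on a non-empty open set $\Omega\subset\R^n$. Then the image of any continuous $\Gamma$-equivariant map $\Phi\colon\Omega\to\R^n$ contains almost every point of $\Omega$. In particular, $\R^n\smallsetminus\Omega$ has no non-empty contractible $\Gamma$-invariant subset.
\end{proposition}

\begin{proof}
The map $b\colon\Omega\times[0,1]\to\R^n$ given by $b(w,t)=(1-t)w+t\Phi(w)$ is equivariant, and $\Gamma$ acts cocompactly on its source. Every point of $\Omega$ is non-recurrent. As in Step~2 above, $b^{-1}(v)$ is therefore compact for almost every $v\in\Omega$.

For such $v$, the local degree of $b(\cdot,t)$ over $v$ is defined and independent of $t$ (see \cite[Ch.~IV, \S5]{Dol72}). It equals $1$ at $t=0$. Hence $v\in\Phi(\Omega)$.

For the last assertion, note that $\Omega$ is a free $\Gamma$-CW complex. It thus admits an equivariant continuous map to any non-empty contractible $\Gamma$-space.
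\end{proof}

\begin{question}
Does Corollary~\ref{cor:curvature} also hold in curvature zero, for every signature?
\end{question}

\end{document}
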